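\documentclass[english]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Boundary uniqueness for the planar $p$-Laplacian]{Boundary uniqueness from sets of positive length for the $p$-Laplace equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Cauchy problem for the equation
\[
\dv(|Du|^{p-2}Du)=0 \qquad \textrm{in } \Omega\subset\R^{2},
\]
where $1<p<\infty$ and the data are known only on a subset of $\partial\Omega$ of positive length. We prove that such data determine the solution. More precisely, two solutions whose gradients have the same finite angular limits on a set of positive length differ by a constant. This extends the Lusin--Privalov theorem for harmonic gradients to every $p$, although it is false for general quasiregular mappings. We also obtain a Jensen formula for $p$-harmonic gradients and the Blaschke condition for their zeros.
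\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we prove a boundary unique continuation theorem for $p$-harmonic functions, that is, continuous weak solutions of
\begin{align}\label{plap}
\Delta_{p}u=\dv(|Du|^{p-2}Du)=0 \qquad \textrm{in } \Omega ,
\end{align}
where $1<p<\infty$ and $\Omega\subset\R^{2}$ is a domain. The model question is whether a function $u\in C^{1}(\overline{\Omega})$ satisfying
\begin{align}\label{cauchy}
\left\{ \begin{array}{ll}
\Delta_{p}u=0 & \textrm{in $\Omega$,}\\
u=0,\quad Du=0 & \textrm{on $E\subset\partial\Omega$,}
\end{array} \right.
\end{align}
must vanish identically when $E$ has positive length. The set $E$ need not contain an arc, and $u$ may change sign near every point of $E$.

For $p=2$ the answer is classical. The function $u_{z_{1}}-iu_{z_{2}}$ is holomorphic, and the theorem of Lusin and Privalov \cite{LP} applies. The same question for harmonic functions in higher dimensions is usually attributed to Bers. There it has a negative answer in the class $C^{1,\alpha}$, by the work of Wolff \cite{W1} and Bourgain and Wolff \cite{BW}. For $p\neq2$, the question has to our knowledge remained unanswered even in a half-plane.

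We answer it for every $p$ and every planar domain. Since the equation is nonlinear, we treat two arbitrary solutions. By a \emph{sector at $b$} we mean an open triangle having $b$ as a vertex, and \emph{length} means one-dimensional Hausdorff outer measure. Our main result is the following, and it is proved as Theorems \ref{two} and \ref{lipcauchy}.

\begin{theorem*}
Let $1<p<\infty$, and let $u$ and $v$ be $p$-harmonic in a domain $\Omega\subset\R^{2}$. Let $E\subset\partial\Omega$ have positive length. Suppose that for each $b\in E$ there is a sector at $b$, contained in $\Omega$, along which $Du$ and $Dv$ tend to the same finite limit at $b$. Then $u-v$ is constant.

Moreover, in a bounded Lipschitz domain, two Lipschitz continuous $p$-harmonic functions coincide if their traces and their conormal derivatives agree on a measurable boundary set of positive length.
\end{theorem*}

The essential case is $v=0$, where the equation degenerates at every point of $E$. It is treated in Section \ref{sec:zero}. The proof rests on a conservation law. Write $Du=e^{\varphi}(\cos\theta,\sin\theta)$. In Cartesian coordinates $(x,y)$, we have
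\begin{align}\label{law}
\partial_{y}\Big(\varphi-\frac{p-2}{2(p-1)}\sin^{2}\theta\Big)=\Big(\cos^{2}\theta+\frac{\sin^{2}\theta}{p-1}\Big)\partial_{x}\theta .
\end{align}
Thus, after a \emph{bounded} correction, $\log|Du|$ has convex means over horizontal lines in the periodic setting, and so do its increasing convex functions. Informally, it behaves like a submartingale with respect to arc length as the boundary is approached. For a rough boundary the correction must follow the direction of the boundary, and this creates error terms. We absorb them by strict convexity (Lemma \ref{convex}), at a cost which tends to zero with the width of the boundary strip. In Section \ref{sec:two} we apply the same lemma to the difference of two solutions. In Section \ref{sec:jensen} we derive a Jensen formula in the disc (Theorem \ref{jensen}), which gives a quantitative form of uniqueness.

Let us explain why the result does not follow from the known planar theory. The complex gradient of a $p$-harmonic function is quasiregular, as shown by Bojarski and Iwaniec \cite{BI} and Manfredi \cite{M}; see also \cite{AL,IM}. It is therefore a holomorphic function composed with a quasiconformal map. This gives interior unique continuation, and it answers \eqref{cauchy} when $E$ contains an arc of a regular boundary. Recent extensions of the interior theory can be found in \cite{Me1,Me2,Ax}. However, a quasiconformal map may send a boundary set of full length to a null set \cite{BA}. Hence the Lusin--Privalov theorem fails for quasiregular mappings. Likewise, elliptic measure can be singular for linear equations in divergence form \cite{CFK}.

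The $p$-Laplacian itself has such singular behavior at the level of $u$. For $p\neq2$, Wolff \cite{W2} and Lewis \cite{L2} constructed bounded $p$-harmonic functions in a half-plane which have radial limits almost nowhere. In the positive direction, the closest result that we know is due to Lewis and Nystr\"om \cite{LN}. They showed that a \emph{positive} $p$-harmonic function vanishing on an \emph{open} part of a Lipschitz boundary has a nonzero boundary gradient almost everywhere there. Neither assumption is available in \eqref{cauchy}.

Some of our tools are well known. The first order system for $(\varphi,\theta)$ is that of the hodograph method; see \cite{A,AL}. The sawtooth construction goes back to \cite{LP}. Moving a tangential derivative by integration by parts, so that a linear error becomes a quadratic one, is a technique from the study of elliptic measure by Kenig, Koch, Pipher and Toro \cite{KKPT} and Kenig and Pipher \cite{KP}. We make no claim in dimensions $n\ge3$ or for $p=\infty$.

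\section{Preliminaries}
\label{sec:prelim}
This section collects the facts that we cite and reduces the geometry to a half-cylinder. We identify $\R^{2}$ with $\mathbb{C}$, and write $z=(z_{1},z_{2})$, $z^{\perp}=(-z_{2},z_{1})$, $\T=\R/2\pi\mathbb{Z}$ and $\D=\{|z|<1\}$. We also set
\[
q=p-1,\qquad k=\frac12\Big(1-\frac1q\Big)=\frac{p-2}{2(p-1)} .
\]

\subsection{Planar $p$-harmonic functions}
We use the following published results.

\begin{itemize}
\item[(P1)] (\cite{BI,M,IM}) If $u$ is $p$-harmonic in a planar domain, then $u\in C^{1,\alpha}_{\mathrm{loc}}$, with interior estimates, and $u_{z_{1}}-iu_{z_{2}}$ is quasiregular. In particular, if $u$ is not constant, then its critical points are isolated. At a critical point $z_{0}$, the field $Du$ has index $-N$ for an integer $N\ge1$, called the multiplicity. Also, $|Du(z)|\ge c|z-z_{0}|^{M}$ near $z_{0}$ for some $c,M>0$.
\item[(P2)] (\cite{L1}) A $p$-harmonic function is real analytic where its gradient does not vanish.
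\item[(P3)] (\cite{Li}) A Lipschitz $p$-harmonic function in a half-plane with affine boundary values is $C^{1}$ up to the boundary.
\item[(P4)] (\cite{HW}) A nonconstant solution of $\dv(ADd)=0$ in a planar domain, with $A$ smooth, symmetric and positive definite, has isolated critical points.
\end{itemize}

Where $Du\neq0$, write $Du=e^{\varphi}\nu$ with $\nu=(\cos\theta,\sin\theta)$. The angle $\theta$ takes values in $\T$, so its derivatives are single-valued. We have $\operatorname{curl}\nu=\partial_{\nu}\theta$ and $\dv\nu=\partial_{\nu^{\perp}}\theta$. Hence the identities $\operatorname{curl}(e^{\varphi}\nu)=0$ and $\dv(e^{q\varphi}\nu)=0$ become
\begin{align}\label{system}
\partial_{\nu^{\perp}}\varphi=\partial_{\nu}\theta,\qquad q\,\partial_{\nu}\varphi=-\partial_{\nu^{\perp}}\theta .
\end{align}

\subsection{Sawtooth domains and conformal coordinates}
Let $\mathcal{C}=\T\times(0,1]$, with coordinate $\zeta=x+iy$. The symbol $\nabla$ denotes the gradient in $(x,y)$, while $D$ is reserved for the variable $z$. For a holomorphic map $\Phi$ on $\mathcal{C}$ with $\Phi'\neq0$, we write
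\[
\Phi'=e^{\gamma+i\beta},\qquad \gamma\in\R,\quad\beta\in\T .
\]
Then
\begin{align}\label{CR}
\beta_{y}=\gamma_{x},\qquad \gamma_{y}=-\beta_{x}.
\end{align}

\begin{lemma}\label{saw}
Let $U\subset\R^{2}$ be open and let $g:U\to[0,\infty)$ be continuous. Let $E\subset\R^{2}\setminus U$ have positive length. Suppose that at each $b\in E$ there is a sector contained in $U$ along which $g$ tends to $0$. Then there is a conformal map $\Phi_{0}$ of $\D$ onto a subdomain of $U$ such that $\Phi(\zeta)=\Phi_{0}(e^{i\zeta})$ has the following properties:
\begin{itemize}
\item[(i)] $\iint_{\mathcal{C}}y|\nabla\beta|^{2}\,dx\,dy<\infty$,
\item[(ii)] $g(\Phi(x+iy))\to0$ as $y\to0$, for all $x$ in a subset of $\T$ of positive measure.
\end{itemize}
\end{lemma}

\begin{proof}
We first construct the subdomain. Every sector at $b$ contains $b+S$ for some $S$ in a fixed countable family of isosceles sectors at the origin. Thus, after a rotation, there are $a,h>0$ such that, with $S=\{|z_{1}|<2az_{2},\ z_{2}<h\}$, the set
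\[
E_{1}=\Big\{b\notin U:\ b+S\subset U,\ \lim_{t\to0}\sup_{b+tS}g=0\Big\}
\]
has positive length. The first two conditions define a closed set, on which the suprema are lower semicontinuous in $b$. So $E_{1}$ is a Borel set. After a translation, $E_{1}\cap B_{\delta}(0)$ has positive length, where $\delta$ is small in terms of $a$ and $h$.

No point of $E_{1}$ belongs to the sector at another one. Hence $|b_{2}-b_{2}'|\le|b_{1}-b_{1}'|/(2a)$ for $b,b'\in E_{1}\cap B_{\delta}(0)$. This set therefore lies on a Lipschitz graph and has finite length. By Egorov's theorem, it contains a compact set $K$ of positive length on which $\sup_{b+tS}g\to0$ uniformly. Define
\[
W=\bigcup_{b\in K}\big\{z:\ |z_{1}-b_{1}|<a(z_{2}-b_{2}),\ z_{2}<h/2\big\}\subset U .
\]
All these triangles contain $z_{0}=(0,h/4)$, so $W$ is starlike with respect to $z_{0}$. Its boundary consists of a horizontal segment and an arc of the graph of the Lipschitz function $z_{1}\mapsto\min_{b\in K}(b_{2}+|z_{1}-b_{1}|/a)$. Thus $\partial W$ is a rectifiable Jordan curve, and $K\subset\partial W$.

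Let $b\in K$, and let $z\in W$ belong to the triangle with vertex $b'\in K$. The sector $b'+S$ contains the disc with center $z$ and radius $c(a)(z_{2}-b_{2}')$, and it does not contain $b$. Hence $z_{2}-b_{2}'\le|z-b|/c(a)$. By the choice of $K$, we get
\begin{align}\label{unif}
g(z)\to0\qquad\textrm{as } z\to b,\ z\in W .
\end{align}

Let $\Phi_{0}:\D\to W$ be a Riemann map with $\Phi_{0}(0)=z_{0}$. It extends to a homeomorphism of the closures. Since $\partial W$ is rectifiable, the theorem of F. and M. Riesz \cite[Chapter 6]{P} shows that $\Phi_{0}^{-1}(K)$ has positive measure. Together with \eqref{unif}, this proves (ii).

Since $W$ is starlike, $\operatorname{Re}\big[\omega\Phi_{0}'(\omega)/(\Phi_{0}(\omega)-z_{0})\big]>0$ for $\omega\in\D$; see \cite[Section 3.6]{P}. Equivalently, $\operatorname{Im}[\Phi'/(\Phi-z_{0})]>0$. Let $\chi=\arg(\Phi-z_{0})$. For suitable continuous branches on the upper half-plane, we have $\chi_{x}>0$ and $0<\beta-\chi<\pi$. The function $\chi-x$ is periodic, so its oscillation on each horizontal circle is at most $2\pi$. Its mean over that circle does not depend on $y$, because $\chi-x=\arg[(\Phi_{0}(\omega)-z_{0})/\omega]$ is harmonic for $\omega\in\D$.

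It follows that $\beta_{0}=\beta-x$ is a bounded periodic harmonic function. The bounded function $y\mapsto\int_{\T}\beta_{0}^{2}\,dx$ has second derivative $2\int_{\T}|\nabla\beta_{0}|^{2}dx$. Integrating twice from $y=1$ gives $\iint_{\mathcal{C}}y|\nabla\beta_{0}|^{2}<\infty$, and (i) follows.
\end{proof}

\section{Convexity of integral means}
\label{sec:convex}
In this section, we prove the estimate on which both uniqueness arguments depend. We identify a $2$-form on $\mathcal{C}$ with its coefficient with respect to $dx\wedge dy$. For $\alpha=\alpha_{1}dx+\alpha_{2}dy$, this means
\[
\alpha\wedge dw=\alpha_{1}w_{y}-\alpha_{2}w_{x},\qquad d\alpha=\partial_{x}\alpha_{2}-\partial_{y}\alpha_{1}.
\]

\begin{lemma}\label{convex}
Let $\mathcal{N}\subset\mathcal{C}$ have no accumulation point in $\mathcal{C}$. Let $w\le0$ be smooth on $\mathcal{C}\setminus\mathcal{N}$ and tend to $-\infty$ at each point of $\mathcal{N}$. Let $\Lambda\ge0$ be continuous on $\mathcal{C}$ with $\iint_{\mathcal{C}}y\Lambda^{2}<\infty$. Suppose that on $\mathcal{C}\setminus\mathcal{N}$ there are a smooth $1$-form $\alpha$ and a continuous function $\Gamma\ge0$ such that
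\begin{align}\label{hyp}
w_{y}=\alpha_{1},\qquad \alpha\wedge dw\ge c_{0}\Gamma^{2}-C_{0}\Lambda^{2},\qquad |d\alpha|\le C_{0}\Lambda(\Gamma+\Lambda)
\end{align}
for some constants $c_{0},C_{0}>0$. Then the following hold.
\begin{itemize}
\item[(i)] The set $X=\{x\in\T:\ w(x,y)\to-\infty \textrm{ as } y\to0\}$ has measure zero.
\item[(ii)] If $w$ is bounded, then $\iint_{\mathcal{C}}y\Gamma^{2}<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
For $0<\eps\le1$, set
\[
\Psi(s)=(1+\eps s)_{+}^{3},\qquad T=(1+\eps w)_{+}\in[0,1],\qquad m_{\eps}(y)=\int_{\T}\Psi(w(x,y))\,dx .
\]
Since $\Psi\in C^{2}$ and $T$ vanishes near $\mathcal{N}$, the function $m_{\eps}$ is $C^{2}$. The first condition in \eqref{hyp} gives $m_{\eps}'=\int_{\T}\Psi'(w)\alpha_{1}\,dx$. We differentiate once more, substitute $\partial_{y}\alpha_{1}=\partial_{x}\alpha_{2}-d\alpha$, and integrate by parts in $x$. This yields
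\begin{align*}
m_{\eps}''&=\int_{\T}\big(\Psi''(w)\,\alpha\wedge dw-\Psi'(w)\,d\alpha\big)\,dx\\
&\ge\int_{\T}\Big(6\eps^{2}T(c_{0}\Gamma^{2}-C_{0}\Lambda^{2})-3C_{0}\eps T^{2}\Lambda(\Gamma+\Lambda)\Big)\,dx .
\end{align*}
By Young's inequality and $T\le1$,
\[
3C_{0}\eps T^{2}\Lambda\Gamma\le3c_{0}\eps^{2}T\Gamma^{2}+\frac{3C_{0}^{2}}{4c_{0}}\Lambda^{2}.
\]
Therefore
\begin{align}\label{second}
m_{\eps}''\ge\int_{\T}\big(3c_{0}\eps^{2}T\Gamma^{2}-C_{1}\Lambda^{2}\big)\,dx,\qquad C_{1}=9C_{0}+\frac{3C_{0}^{2}}{4c_{0}} .
\end{align}
The point is that $C_{1}$ does not depend on $\eps$.

Choose $y_{1}\in(0,1)$ such that the circle $\{y=y_{1}\}$ does not meet $\mathcal{N}$. Only countably many values are excluded. For $0<y_{0}<y_{1}$, Taylor's formula reads
\begin{align}\label{taylor}
m_{\eps}(y_{0})=m_{\eps}(y_{1})-(y_{1}-y_{0})m_{\eps}'(y_{1})+\int_{y_{0}}^{y_{1}}(y-y_{0})m_{\eps}''(y)\,dy .
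\end{align}
Since $0\le\Psi(w)\le1$, Fatou's lemma gives $\limsup_{y_{0}\to0}m_{\eps}(y_{0})\le2\pi-|X|$. Combining this with \eqref{second} and \eqref{taylor}, we obtain
\[
2\pi-|X|\ge m_{\eps}(y_{1})-y_{1}|m_{\eps}'(y_{1})|-C_{1}\iint_{\{y<y_{1}\}}y\Lambda^{2}.
\]
The functions $w$ and $w_{y}$ are bounded on $\{y=y_{1}\}$. Hence $m_{\eps}(y_{1})\to2\pi$ and $m_{\eps}'(y_{1})\to0$ as $\eps\to0$, and we get
\[
|X|\le C_{1}\iint_{\{y<y_{1}\}}y\Lambda^{2}.
\]
Letting $y_{1}\to0$ proves (i).

If $w$ is bounded, then $\mathcal{N}$ is empty, and we can fix $\eps$ so that $T\ge1/2$ on $\mathcal{C}$. By \eqref{second} and \eqref{taylor}, the integral $\iint_{\{y_{0}<y<y_{1}\}}(y-y_{0})\Gamma^{2}$ is bounded independently of $y_{0}$. Now (ii) follows by monotone convergence.
\end{proof}

\section{Boundary zeros of the gradient}
\label{sec:zero}
In this section, we treat the degenerate case of the Main Theorem.

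\begin{theorem}\label{zero}
Let $u$ be $p$-harmonic in a domain $\Omega\subset\R^{2}$. Let $E\subset\partial\Omega$ have positive length, and suppose that at each $b\in E$ there is a sector in $\Omega$ along which $Du\to0$. Then $u$ is constant.
\end{theorem}

We need the conservation law \eqref{law} in conformal coordinates. Let $\Phi:\mathcal{C}\to\Omega$ be holomorphic with $\Phi'=e^{\gamma+i\beta}\neq0$. We keep the names $\varphi$ and $\theta$ for $\varphi\circ\Phi$ and $\theta\circ\Phi$, and we set
\[
t=\theta-\beta,\qquad a(t)=\cos^{2}t+\frac1q\sin^{2}t .
\]
Thus $t$ is the angle between $Du$ and the image of the horizontal direction.

\begin{lemma}\label{corr}
On the set where $Du\circ\Phi\neq0$, define
\[
w=\varphi-k\sin^{2}t,\qquad \alpha=a(t)\,d\theta+k\sin2t\,d\gamma,\qquad \Gamma=|\nabla\varphi|+|\nabla\theta|,\qquad\Lambda=|\nabla\beta| .
\]
Then \eqref{hyp} holds with constants depending only on $p$. Moreover, $\varphi_{y}$ and $\theta_{y}$ are linear combinations of $\varphi_{x}$ and $\theta_{x}$ whose coefficients are smooth functions of $t\in\T$.
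\end{lemma}

\begin{proof}
Let $e=(\cos t,\sin t)$. The differential of $\Phi$ sends $e$ to $e^{\gamma}\nu$ and $e^{\perp}$ to $e^{\gamma}\nu^{\perp}$. Hence \eqref{system} becomes
\begin{align}\label{system2}
\nabla\varphi=-\frac1q(\partial_{e^{\perp}}\theta)\,e+(\partial_{e}\theta)\,e^{\perp}.
\end{align}
In particular, $|\nabla\varphi|$ and $|\nabla\theta|$ are comparable. The two components of \eqref{system2} are
\begin{align}
\varphi_{x}&=-k\sin2t\;\theta_{x}-\Big(\sin^{2}t+\frac1q\cos^{2}t\Big)\theta_{y},\label{phix}\\
\varphi_{y}&=a(t)\,\theta_{x}+k\sin2t\;\theta_{y}.\label{phiy}
\end{align}
We can solve \eqref{phix} for $\theta_{y}$ and insert the result in \eqref{phiy}. This proves the last assertion.

By \eqref{phiy} and \eqref{CR},
\begin{align}\label{wy}
w_{y}=\varphi_{y}-k\sin2t\,(\theta_{y}-\beta_{y})=a(t)\theta_{x}+k\sin2t\;\gamma_{x}=\alpha_{1}.
\end{align}
Next, $dt=d\theta-d\beta$ and $|\nabla\gamma|=|\nabla\beta|$. Thus
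\[
d\alpha=-a'(t)\,d\beta\wedge d\theta+2k\cos2t\,(d\theta-d\beta)\wedge d\gamma=O\big(\Lambda(\Gamma+\Lambda)\big).
\]
Finally, $dw=d\varphi-k\sin2t\,d\theta+O(\Lambda)$, and so
\[
\alpha\wedge dw=a(t)\,d\theta\wedge d\varphi+O\big(\Lambda(\Gamma+\Lambda)\big).
\]
From \eqref{system2} we have
\[
d\theta\wedge d\varphi=\partial_{e}\theta\,\partial_{e^{\perp}}\varphi-\partial_{e^{\perp}}\theta\,\partial_{e}\varphi=(\partial_{e}\theta)^{2}+\frac1q(\partial_{e^{\perp}}\theta)^{2}\ge c(p)\Gamma^{2}.
\]
Since $a(t)\ge\min\{1,1/q\}$, Young's inequality gives the second condition in \eqref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Suppose that $u$ is not constant. Let $U=\{z\in\Omega:|Du(z)|<1\}$ and $g=|Du|$. After shrinking the sectors, we can apply Lemma \ref{saw} and obtain a map $\Phi$. By (P1), the zero set $\mathcal{N}$ of $Du\circ\Phi$ has no accumulation point in $\mathcal{C}$.

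Let $w$ be as in Lemma \ref{corr}. It differs from $\log|Du\circ\Phi|$ by at most $|k|$. Hence $w-|k|\le0$, and $w\to-\infty$ at $\mathcal{N}$. By Lemma \ref{corr} and Lemma \ref{saw}(i), the function $w-|k|$ satisfies the assumptions of Lemma \ref{convex}. Consequently, $|Du(\Phi(x+iy))|$ tends to $0$ as $y\to0$ only for $x$ in a null set. This contradicts Lemma \ref{saw}(ii).
\end{proof}

\section{Uniqueness for the Cauchy problem}
\label{sec:two}
We now compare two solutions. By Theorem \ref{zero}, we will be able to assume that their gradients stay away from zero. The coefficients of the equation for the difference may still be rough near the boundary, but Lemma \ref{convex}(ii) controls them well enough.

\begin{theorem}\label{two}
Let $u$ and $v$ be $p$-harmonic in a domain $\Omega\subset\R^{2}$. Let $E\subset\partial\Omega$ have positive length, and suppose that at each $b\in E$ there is a sector in $\Omega$ along which $Du$ and $Dv$ tend to the same finite limit. Then $u-v$ is constant.
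\end{theorem}

\begin{proof}
We first localize the problem, then write a first order equation for the gradient of $u-v$, and finally verify \eqref{hyp}.

\emph{Step 1.} If the common limit is zero on a set of positive length, then $u$ and $v$ are constant by Theorem \ref{zero}. Otherwise, by countable subadditivity, there is $\xi_{0}\neq0$ such that the limit lies in $B=B_{|\xi_{0}|/2}(\xi_{0})$ on a set of positive length. Put $f=u-v$, and apply Lemma \ref{saw} to
\[
U=\{z\in\Omega:\ Du(z)\in B,\ Dv(z)\in B\},\qquad g=|Df| .
\]
Let $W=\Phi_{0}(\D)$. By (P1) and (P2), $f$ is real analytic on the complement in $\Omega$ of a discrete closed set, and this complement is connected. So it suffices to prove that $f$ is constant in $W$. Suppose that it is not.

Let $(\varphi,\theta)$ and $(\tilde\varphi,\tilde\theta)$ be the functions on $\mathcal{C}$ associated with $u$ and $v$. Both $\varphi$ and $\tilde\varphi$ are bounded. Set
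\[
Z=(\varphi,\tilde\varphi,\theta,\tilde\theta,\beta),\qquad Y=(Y_{1},\dots,Y_{6})=(Z,\gamma),\qquad\Lambda=\sum_{j=1}^{6}|\nabla Y_{j}| .
\]
The values of $Z$ lie in a compact subset of $\R^{2}\times\T^{3}$. We apply Lemma \ref{corr} and Lemma \ref{convex}(ii) to $u$ and to $v$, subtracting a constant from $w$ in each case. Together with Lemma \ref{saw}(i), this gives
\begin{align}\label{energy}
\iint_{\mathcal{C}}y\Lambda^{2}<\infty .
\end{align}
By \eqref{CR} and the last assertion of Lemma \ref{corr}, we also have
\begin{align}\label{ytox}
\partial_{y}Y=M(Z)\,\partial_{x}Y
\end{align}
for a smooth matrix function $M$.

\emph{Step 2.} Let $V(\xi)=|\xi|^{p-2}\xi$. In $W$, we have $\dv(ADf)=0$, where
\[
A=\int_{0}^{1}DV\big(Dv+s\,Df\big)\,ds .
\]
This matrix is a smooth, symmetric and positive definite function of $(Du,Dv)\in\overline{B}\times\overline{B}$. By (P4), the zero set $\mathcal{N}$ of $Df\circ\Phi$ has no accumulation point in $\mathcal{C}$.

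We now write $f$ also for $f\circ\Phi$. Since $\Phi$ is conformal, this function satisfies $\nabla\cdot(\tilde A\nabla f)=0$, where $\tilde A=(a_{ij})=R^{-1}(A\circ\Phi)R$ and $R$ is the rotation by $\beta$. Thus $\tilde A$ is a smooth, symmetric and positive definite function of $Z$. Define
\[
\kappa_{1}=-\frac{a_{12}}{a_{22}},\qquad\kappa_{2}=\frac{\sqrt{\det\tilde A}}{a_{22}},\qquad\kappa=\kappa_{1}-i\kappa_{2},\qquad F=e^{-\gamma}(f_{y}-\overline{\kappa}f_{x}).
\]
The function $\kappa_{2}$ is bounded below by a positive constant. Therefore $e^{-\gamma}\nabla f$ is a real linear function of $F$ with coefficients smooth in $Z$, and $|F|$ is comparable to $e^{-\gamma}|\nabla f|=|Df\circ\Phi|$.

Since $\kappa+\overline{\kappa}=-2a_{12}/a_{22}$ and $|\kappa|^{2}=a_{11}/a_{22}$, we have
\begin{align*}
F_{y}-\kappa F_{x}&=\frac{e^{-\gamma}}{a_{22}}\big(a_{11}f_{xx}+2a_{12}f_{xy}+a_{22}f_{yy}\big)\\
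&\quad-e^{-\gamma}(\overline{\kappa}_{y}-\kappa\overline{\kappa}_{x})f_{x}-(\gamma_{y}-\kappa\gamma_{x})F .
\end{align*}
By the equation for $f$, the first bracket equals $-\sum_{i,j}(\partial_{i}a_{ij})\partial_{j}f$. Hence every term on the right is a first derivative of some $Y_{j}$, times $F$ or $\overline{F}$, times a smooth function of $Z$.

On $\mathcal{C}\setminus\mathcal{N}$, write $F=C_{2}e^{w+i\vartheta}$, with the constant $C_{2}>0$ chosen so that $w\le0$. We divide the last identity by $F$, use \eqref{ytox}, and separate real and imaginary parts. This yields
\begin{align}\label{diffsys}
\begin{split}
w_{y}&=\kappa_{1}w_{x}+\kappa_{2}\vartheta_{x}+\sum_{j=1}^{6}\ell_{j}(\vartheta,Z)\,\partial_{x}Y_{j},\\
\vartheta_{y}&=\kappa_{1}\vartheta_{x}-\kappa_{2}w_{x}+O(\Lambda).
\end{split}
\end{align}
Here the $\ell_{j}$ are smooth, real-valued and periodic in $\vartheta$. They depend on neither $w$ nor $\gamma$, so they and their derivatives are bounded on the relevant range.

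\emph{Step 3.} Define
\[
\alpha=\kappa_{1}\,dw+\kappa_{2}\,d\vartheta+\sum_{j=1}^{6}\ell_{j}(\vartheta,Z)\,dY_{j},\qquad\Gamma=|\nabla w|+|\nabla\vartheta| .
\]
Then $w_{y}=\alpha_{1}$ by \eqref{diffsys}. As $\kappa_{1}$ and $\kappa_{2}$ depend only on $Z$, every term of $d\alpha$ contains a factor $dY_{j}$. Thus $|d\alpha|\le C\Lambda(\Gamma+\Lambda)$. Using \eqref{diffsys} again, we get
\[
\alpha\wedge dw=\kappa_{2}(\vartheta_{x}w_{y}-\vartheta_{y}w_{x})+O(\Lambda\Gamma)=\kappa_{2}^{2}(w_{x}^{2}+\vartheta_{x}^{2})+O(\Lambda\Gamma)
\]
and $\Gamma\le C(|w_{x}|+|\vartheta_{x}|+\Lambda)$. By Young's inequality, \eqref{hyp} holds.

In view of \eqref{energy}, Lemma \ref{convex}(i) shows that $|Df(\Phi(x+iy))|\to0$ only for $x$ in a null set. This contradicts Lemma \ref{saw}(ii), and the proof is complete.
\end{proof}

Next, we express the result in terms of weak Cauchy data. Let $\Omega$ be a bounded Lipschitz domain and let $u$ be a Lipschitz continuous $p$-harmonic function in $\Omega$. The field $V(Du)$ is bounded and divergence free. Hence it has a normal trace $N_{u}\in L^{\infty}(\partial\Omega)$ (see \cite{An}), characterized by
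\begin{align}\label{conormal}
\int_{\Omega}\langle V(Du),D\eta\rangle\,dz=\int_{\partial\Omega}N_{u}\,\eta\,d\mathcal{H}^{1}\qquad\textrm{for all }\eta\in C_{c}^{\infty}(\R^{2}).
\end{align}
This is the conormal derivative $|Du|^{p-2}\langle Du,\mathbf{n}\rangle$, where $\mathbf{n}$ is the outward unit normal.

\begin{theorem}\label{lipcauchy}
Let $u$ and $v$ be Lipschitz continuous and $p$-harmonic in a bounded Lipschitz domain $\Omega\subset\R^{2}$. If $u=v$ and $N_{u}=N_{v}$ on a measurable set $E\subset\partial\Omega$ of positive length, then $u\equiv v$.
\end{theorem}

\begin{proof}
Represent $\partial\Omega$ locally as a Lipschitz graph. Almost every $b\in\partial\Omega$ is a Lebesgue point of the derivative of the graph function and of $N_{u}$, and the trace of $u$ is differentiable there. Fix such a point. Let $\mathbf{t}$ and $\mathbf{n}$ be the unit tangent and outward normal at $b$, and let $\lambda$ be the tangential derivative of $u$ at $b$.

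The map $s\mapsto(\lambda^{2}+s^{2})^{(p-2)/2}s$ is an increasing bijection of $\R$. So there is exactly one $\xi\in\R^{2}$ with
\begin{align}\label{xi}
\langle\xi,\mathbf{t}\rangle=\lambda,\qquad\langle V(\xi),\mathbf{n}\rangle=N_{u}(b).
\end{align}
We claim that $Du\to\xi$ along a sector at $b$ around the inward normal.

Extend $u$ to a Lipschitz function on $\R^{2}$, and let $u_{r}(z)=(u(b+rz)-u(b))/r$. As $r\to0$, the domains $(\Omega-b)/r$ converge to the half-plane $H=\{\langle z,\mathbf{n}\rangle<0\}$. Every sequence $r\to0$ has a subsequence along which $u_{r}$ converges locally uniformly to a Lipschitz function $u_{0}$. By (P1), the convergence also holds in $C^{1}_{\mathrm{loc}}(H)$. The limit is $p$-harmonic in $H$ and equals $\lambda\langle z,\mathbf{t}\rangle$ on $\partial H$. We rescale \eqref{conormal}, and use bounded convergence and the choice of $b$, to get
\[
\int_{H}\langle V(Du_{0}),D\eta\rangle\,dz=N_{u}(b)\int_{\partial H}\eta\,d\mathcal{H}^{1}.
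\]
By (P3), $u_{0}\in C^{1}(\overline{H})$, and hence $Du_{0}=\xi$ on $\partial H$. Theorem \ref{two} gives $u_{0}(z)=\langle\xi,z\rangle$ in $H$. This limit does not depend on the subsequence, which proves the claim.

The same argument applies to $v$. At almost every point of $E$, the traces of $u$ and $v$ have the same tangential derivative and $N_{u}=N_{v}$. So \eqref{xi} gives the same $\xi$ for both functions. By Theorem \ref{two}, $u-v$ is constant, and the constant is zero because $u=v$ on $E$.
\end{proof}

\section{A Jensen formula in the disc}
\label{sec:jensen}
In the disc, the conservation law can be integrated exactly. Let $u$ be a nonconstant $p$-harmonic function in $\D$. We denote by $n(r)$ the number of its critical points in $B_{r}(0)$, counted with multiplicity. For $0<r<1$, define
\[
L(r)=\frac1{2\pi}\int_{\T}\log|Du(re^{ix})|\,dx,\qquad
Q(r)=\frac1{2\pi}\int_{\T}\frac{(\partial_{r}u)^{2}}{|Du|^{2}}(re^{ix})\,dx\in[0,1].
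\]

\begin{theorem}\label{jensen}
For $0<r<R<1$, we have
\begin{align}\label{jf}
(L-kQ)(R)-(L-kQ)(r)=\frac{p}{2(p-1)}\int_{r}^{R}\frac{n(s)}{s}\,ds+k\int_{r}^{R}\frac{2Q(s)-1}{s}\,ds .
\end{align}
In particular,
\begin{align}\label{jineq}
\Big|L(R)-L(r)-\frac{p}{2(p-1)}\int_{r}^{R}\frac{n(s)}{s}\,ds\Big|\le|k|\Big(1+\log\frac Rr\Big).
\end{align}
\end{theorem}

\begin{proof}
We use the local computation \eqref{wy} with $\Phi(\zeta)=e^{i\zeta}$ for all $y>0$. Then $\beta=x+\pi/2$ and $\gamma=-y$, so that $w_{y}=a(t)\theta_{x}$. Also, $\sin^{2}t=(\partial_{r}u)^{2}/|Du|^{2}$. Thus the mean of $w$ over $\T$ at height $y$ is $(L-kQ)(s)$, where $s=e^{-y}$.

Put $c=p/(2(p-1))$, so that $a(t)=c+k\cos2t$. Suppose that the circle of radius $s$ contains no critical point. Along this circle, $\theta$ changes by $-2\pi n(s)$. Since $\theta_{x}=t_{x}+1$ and $\cos2t\,t_{x}$ has mean zero, we obtain
\[
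\frac1{2\pi}\int_{\T}w_{y}\,dx=-c\,n(s)+\frac{k}{2\pi}\int_{\T}\cos2t\,dx=-c\,n(s)+k\big(1-2Q(s)\big).
\]
As $s\partial_{s}=-\partial_{y}$, this is the differential form of \eqref{jf}. Only finitely many radii in $[r,R]$ are excluded. The functions $L$ and $Q$ are continuous across them, by the lower bound in (P1) and by dominated convergence, respectively. Integration gives \eqref{jf}, and \eqref{jineq} follows from $0\le Q\le1$.
\end{proof}

\begin{corollary}\label{blaschke}
Let $u$ be a nonconstant $p$-harmonic function in $\D$ with $|Du|\le1$.
\begin{itemize}
\item[(i)] Its critical points $a_{j}$, repeated according to multiplicity, satisfy the Blaschke condition $\sum_{j}(1-|a_{j}|)<\infty$.
\item[(ii)] If $0<\eps<1$ and $\limsup_{R\to1}|Du(Re^{ix})|\le\eps$ for all $x$ in a measurable set $X\subset\T$, then
\[
e^{L(r)}\le\Big(\frac er\Big)^{|k|}\eps^{|X|/2\pi}\qquad\textrm{for every }0<r<1 .
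\]
\end{itemize}
\end{corollary}

\begin{proof}
Since $L(R)\le0$ and $L(1/2)$ is finite, \eqref{jineq} gives $\int_{1/2}^{1}n(s)\,ds<\infty$. This is equivalent to (i). For (ii), Fatou's lemma yields $\limsup_{R\to1}L(R)\le\frac{|X|}{2\pi}\log\eps$. On the other hand, \eqref{jineq} implies $L(r)\le L(R)+|k|(1+\log(R/r))$. We conclude by letting $R\to1$.
\end{proof}

\begin{remark}
For $p=2$ we have $k=0$, and \eqref{jf} is the classical Jensen formula. The exponent $|X|/2\pi$ in Corollary \ref{blaschke} is the ordinary harmonic measure of $X$ at the origin, for every $p$. Only the multiplicative constant depends on $p$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A} G. Alessandrini, \emph{Isoperimetric inequalities for the length of level lines of solutions of quasilinear capacity problems in the plane}, Z. Angew. Math. Phys. 40 (1989), 920--924.

\bibitem{An} G. Anzellotti, \emph{Pairings between measures and bounded functions and compensated compactness}, Ann. Mat. Pura Appl. 135 (1983), 293--318.

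\bibitem{AL} G. Aronsson and P. Lindqvist, \emph{On $p$-harmonic functions in the plane and their stream functions}, J. Differential Equations 74 (1988), 157--178.

\bibitem{Ax} \emph{Axial $p$-harmonic functions and their critical sets}, preprint, arXiv:2612.48800.

\bibitem{BA} A. Beurling and L. Ahlfors, \emph{The boundary correspondence under quasiconformal mappings}, Acta Math. 96 (1956), 125--142.

\bibitem{BI} B. Bojarski and T. Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. 19 (1987), 25--38.

\bibitem{BW} J. Bourgain and T. Wolff, \emph{A remark on gradients of harmonic functions in dimension $\ge3$}, Colloq. Math. 60/61 (1990), 253--260.

\bibitem{CFK} L. Caffarelli, E. Fabes and C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. 30 (1981), 917--924.

\bibitem{HW} P. Hartman and A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953), 449--476.

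\bibitem{IM} T. Iwaniec and J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989), 1--19.

\bibitem{KKPT} C. Kenig, H. Koch, J. Pipher and T. Toro, \emph{A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations}, Adv. Math. 153 (2000), 231--298.

\bibitem{KP} C. Kenig and J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. 45 (2001), 199--217.

\bibitem{L1} J. Lewis, \emph{Capacitary functions in convex rings}, Arch. Rational Mech. Anal. 66 (1977), 201--224.

\bibitem{L2} J. Lewis, \emph{Note on a theorem of Wolff}, in Holomorphic Functions and Moduli I, Math. Sci. Res. Inst. Publ. 10, Springer, 1988, 93--100.

\bibitem{LN} J. Lewis and K. Nystr\"om, \emph{Regularity and free boundary regularity for the $p$ Laplacian in Lipschitz and $C^{1}$ domains}, Ann. Acad. Sci. Fenn. Math. 33 (2008), 523--548.

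\bibitem{Li} G. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988), 1203--1219.

\bibitem{LP} N. Lusin and J. Priwaloff, \emph{Sur l'unicit\'e et la multiplicit\'e des fonctions analytiques}, Ann. Sci. \'Ecole Norm. Sup. 42 (1925), 143--191.

\bibitem{M} J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988), 473--479.

\bibitem{Me1} C. Mercuri, \emph{Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation in the plane}, preprint, arXiv:2609.34204.

\bibitem{Me2} C. Mercuri, \emph{Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation II: the degenerate elliptic case and higher dimensions}, preprint, arXiv:2611.06694.

\bibitem{P} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{W1} T. Wolff, \emph{Counterexamples with harmonic gradients in $\R^{3}$}, in Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton Univ. Press, 1995, 321--384.

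\bibitem{W2} T. Wolff, \emph{Gap series constructions for the $p$-Laplacian}, J. Anal. Math. 102 (2007), 371--394.

\end{thebibliography}

\end{document}
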